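\documentclass[12pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\head}[1]{\vskip1ex\noindent{\bf #1}}

\begin{document}

\title{Rational algebras which are not\\ the cohomology of any space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Take the exterior algebra over $\Q(\sqrt2)$ on three
generators of degree one, and keep the elements whose constant term is
rational. This is a graded commutative $\Q$-algebra of dimension 15.
We prove that
\begin{itemize}
\item it is not the rational cohomology ring of any topological space;
\item in every dimension $n\geq4$, and in no smaller one, there is a
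Poincar\'e duality algebra with the same property;
\item there is an algebra of dimension 16, with first Betti number one,
which is not a cohomology ring over any field of characteristic zero.
\end{itemize}
So Quillen's theorem, that every differential graded Lie algebra in
positive degrees comes from a space, fails as soon as one generator of
degree zero is allowed. No finiteness or formality is assumed of the
space. The obstruction comes from the transcendence of the exponential
which turns a flat connection into its holonomy.
\end{abstract}

\section{Introduction}

This paper concerns the dictionary between cell complexes and free
differential graded Lie algebras (DGLAs), read in the direction from
algebra to topology. We first recall what is known about it.

In the absence of 1-cells the dictionary is complete. By Quillen
\cite{Q}, every DGLA over $\Q$ in positive degrees models a simply
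connected space. In particular every graded commutative $\Q$-algebra $A$
of finite type with $A^0=\Q$ and $A^1=0$ is a cohomology ring. Sullivan
\cite{S2} extended the theory to nilpotent spaces. He and Barge
\cite{Ba} also showed that a Poincar\'e duality algebra with $A^1=0$ is
the ring of a closed manifold, subject to conditions on the intersection
form and the Pontryagin numbers in dimensions divisible by four.

Lawrence and Sullivan \cite{LS} asked what becomes of the Lie algebra
picture when 1-cells are present, and found the model of the interval.
An edge is a generator of degree zero, and the flow which it generates
carries one endpoint to the other in unit time. Buijs, F\'elix, Murillo
and Tanr\'e \cite{BFMT} built on this to attach a completed free DGLA to
every complex. The converse half of Quillen's theorem then becomes the
following question.

\begin{prob}
Is every finitely generated completed free DGLA in non-negative degrees
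the model of a cell complex? Is it at least true that every finite
dimensional graded commutative $\Q$-algebra with $A^0=\Q$ is the
cohomology ring of a space?
\end{prob}

We will see that both answers are negative. The first example is a
Galois twisted form of the cohomology of a wedge of two 3-tori
(Theorem~\ref{wedge}). Twisted connected sums of tori give examples with
Poincar\'e duality, from dimension four on (Theorem~\ref{pd}). A
different example has $\dim A^1=1$ and survives every extension of the
ground field (Theorem~\ref{circle}). These are the first places where a
failure can occur. Besides Quillen's theorem for $A^1=0$, there is
Sullivan's theorem \cite{S1} for Poincar\'e duality in dimension three,
and every DGLA with generators corresponding only to 1-cells and 2-cells
is a model (Theorem~\ref{two}). We do not characterize the algebras which
are cohomology rings; that remains open.

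The reason for the failure is this. A DGLA sees a flat connection $x\xi$
through its coefficient $x$, while the twisted cochains of a space depend
only on the holonomies $e^{x\xi}$ along the edges. These exponentials
satisfy very few algebraic relations. The field of Laurent series
therefore has many discontinuous derivations which move the holonomies in
a prescribed way, and each of them acts on the cochains of every space.
This forces relations in cohomology (Theorem~\ref{rel}) which a DGLA is
free to violate.

\head{Previous work:} The natural candidate for a space with a given
model is the geometric realization of that model. For the model of $X$
this is the Bousfield--Kan $\Q$-completion of $X$ \cite{BFMT,FFM}, which
can have too much cohomology, as Ivanov and Mikhailov \cite{IM} showed for
a wedge of two circles; see also \cite{G}. This rules out one candidate
but not the others. (The September 2024 version of the preprint \cite{Z}
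states that the realization has the expected cohomology whenever the
latter is of finite type. Its proof identifies the chains on an inverse
limit with the inverse limit of the chains, and the statement is
incompatible with \cite{IM} and with our results.)

The closest earlier obstruction is due to Dimca, Papadima and Suciu
\cite{DPS}. They proved that the resonance varieties of a finitely
presented 1-formal group are unions of rational linear subspaces, so that
some algebras are not the rings of \emph{formal finite} complexes. Budur
and Wang \cite{BW} obtained related restrictions from the Ax--Lindemann
theorem, and the use of transcendence to compare connections with local
systems goes back to Simpson \cite{Si}. We owe to these papers the idea
of looking at the exponential. They rely on the jump loci of a finite
complex being algebraic, and for infinite complexes the conclusion of
\cite{DPS} is false (see \S6). We know of no earlier example of a finite
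dimensional connected graded commutative $\Q$-algebra which is not a
cohomology ring.

\section{Preliminaries on holonomies}

{\bf DGLAs and their rings.} An \emph{algebra} is a finite dimensional
graded commutative $\Q$-algebra in non-negative degrees with $A^0=\Q$.
Spaces are path connected and otherwise arbitrary, and cohomology is
singular. For a $\Q$-vector space $M$ we have
$H^p(X;M)={\rm Hom}(H_p(X;\Q),M)$. This equals $H^p(X;\Q)\otimes M$ when
the $p$th Betti number is finite.

A \emph{minimal DGLA} is the completed free Lie algebra on a graded vector
space $V$ in non-negative degrees, with a differential of degree $-1$
which has no linear term. The dual of the quadratic term is a product on
$\Q\oplus(sV)^*$, where $s$ raises degrees by one. We call this the
\emph{ring} of the DGLA. Every algebra $A$ is the ring of a minimal DGLA
$L(A)$ with purely quadratic differential. The based Lie model of a space
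$X$ is quasi-isomorphic to a minimal DGLA whose ring is $H^*(X;\Q)$
\cite{BFMT}. So if $A$ is not a cohomology ring, then $L(A)$ is not the
model of a space, and neither is any DGLA obtained from it by adding
higher terms to the differential.

\head{Twisted cochains.} Let $R$ be a commutative $\Q$-algebra. For a
singular simplex $s$, write $s_{i_0\ldots i_p}$ for the simplex spanned by
the listed vertices. A \emph{holonomy} on $X$ is a function $\chi$ from
singular 1-simplices to units of $R$, such that
$\chi(s_{02})=\chi(s_{01})\chi(s_{12})$ for every 2-simplex $s$. It
defines a local system of rank one, whose cohomology $H^*(X;R_\chi)$ is
computed on $R$-valued cochains by
$$(d_\chi c)(s)=\chi(s_{01})\,c(s_{1\ldots p+1})
 +\sum_{i=1}^{p+1}(-1)^ic(s_{0\ldots\hat\imath\ldots p+1})\>.$$
If $c$ is a $p$-cochain for $\chi$ and $c'$ is a $q$-cochain for $\chi'$,
their cup product is the cochain for $\chi\chi'$ given by
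$$(c\cup c')(s)=c(s_{0\ldots p})\,\chi'(s_{0p})\,c'(s_{p\ldots p+q})\>.$$
It is associative, and
$d_{\chi\chi'}(c\cup c')=d_\chi c\cup c'+(-1)^pc\cup d_{\chi'}c'$. For the
holonomy $1$ these are the ordinary differential $d$ and cup product.

\head{Power series.} Let $F$ be a field of characteristic zero. A cochain
with values in $F[[x]]$ is the same as a series $c=\sum c_ix^i$ of
$F$-valued cochains, and we write $c(0)=c_0$. If $v$ is an ordinary
1-cocycle with values in $xF[[x]]$, then its exponential $e^v$, taken edge
by edge, is a holonomy. We abbreviate $d_{e^v}$ to $d_v$. If
$v=x^i\theta+O(x^{i+1})$, then directly from the definition
\begin{equation}\label{first}
\hbox{the coefficient of $x^i$ in $d_vc$ is }\ dc_i+\theta\cup c(0)\>.
\end{equation}
In particular $[\theta]\,[c(0)]=0$ whenever $d_vc=0$.

\head{Derivations of the coefficients.} Let $\chi$ be a holonomy with
values in a field $\Omega$, and let $\delta$ be any derivation of
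$\Omega$. It acts on cochains through their values. The function
$\theta=\delta\chi/\chi$ is an ordinary 1-cocycle, and applying $\delta$
to the definition of $d_\chi$ gives
$$\delta(d_\chi c)=d_\chi(\delta c)+\theta\cup c\>.$$
Suppose that $\alpha$ is a cocycle for $\chi$ and $\beta$ is a cocycle for
$\chi^{-1}$. Then $\alpha\cup\beta$ is an ordinary cocycle, and
\begin{equation}\label{der}
\theta\cup\alpha\cup\beta=-d(\delta\alpha\cup\beta)\>.
\end{equation}
No continuity is required of $\delta$. The derivations which we need are
supplied by Lemma~1 in the Appendix.

\section{Twisted wedges of tori}

Let $\xi$ be a 1-cocycle on $X$ with values in $F$. Say that a class in
$H^*(X;F)$ \emph{extends along} $\xi$ if it equals $[\alpha(0)]$ for some
$F[[x]]$-valued cochain $\alpha$ with $d_{x\xi}\alpha=0$. Such a class is
annihilated by $[\xi]$. A product of two such classes is annihilated by
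much more.

\begin{thm}\label{rel}
Let $X$ be any space, and suppose that $a,b\in H^*(X;F)$ extend along
$\xi$. Then $[\tau\circ\xi]\,a\,b=0$ for every $\Q$-linear map
$\tau\colon F\to F$.
\end{thm}

\begin{proof}
Let $\alpha(x)$ and $\beta(x)$ be extensions, and put $\chi=e^{x\xi}$.
Then $\beta(-x)$ is a cocycle for $\chi^{-1}$. By Lemma~1 the field
$F((x))$ has a derivation $\delta$ with
$\delta e^{\lambda x}=\tau(\lambda)e^{\lambda x}$ for all $\lambda\in F$.
For this derivation $\delta\chi/\chi=\tau\circ\xi$. By \eqref{der}, the
cochain $(\tau\circ\xi)\cup\alpha(x)\cup\beta(-x)$ is the ordinary
coboundary of a cochain with values in $F((x))$. Take the coefficient of
$x^0$ on both sides.
\end{proof}

For a number field $k$, consider the exterior algebra over $k$ on $n$
generators of degree one. The elements with rational constant term form
the $\Q$-algebra
$$A_n(k)=\Q\oplus\Lambda^1_k(k^n)\oplus\cdots\oplus\Lambda^n_k(k^n)\>.$$
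After a finite extension of scalars it becomes the cohomology ring of a
wedge of $[k:\Q]$ copies of the torus $T^n$.

\begin{thm}\label{wedge}
Let $k\neq\Q$ be a number field and let $n\geq3$. Then $A_n(k)$ is not the
rational cohomology ring of any space. Indeed, no space has a rational
cohomology ring which agrees with $A_n(k)$ in degrees at most three.
\end{thm}

\begin{proof}
Suppose that $X$ is such a space. Let $F$ be a Galois closure of $k$, and
write $H^p=H^p(X;F)$. Since $k\otimes F$ is a product of copies of $F$,
$$H^p=\Lambda^pU_0\oplus\cdots\oplus\Lambda^pU_m\qquad(p=1,2,3)\>.$$
Here $m\geq1$, each $U_i$ has dimension $n$ over $F$, and products between
different summands vanish. The Galois group, acting on the coefficients,
permutes the $U_i$ transitively. Put $E^p=\bigoplus_{i\geq1}\Lambda^pU_i$
and fix a non-zero $\xi\in U_0$. We will use two properties of this ring.
\begin{itemize}
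\item[(a)] The kernel of $\xi\colon H^2\to H^3$ is $E^2\oplus\xi U_0$, and
the image lies in $\Lambda^3U_0$.
\item[(b)] If $u\in E^1$ and $uab=0$ for all $a,b\in E^1$, then $u=0$.
\end{itemize}
Choose cocycle representatives for $H^1$, linearly over $F$, and use the
same letter for a class and its representative. Our aim is to show that
all of $E^1$ extends along $\xi$. We first do this along a curve tangent
to $\xi$, and then show that the curve is straight.

\vskip1ex\noindent\emph{Step 1. There are a series $v=x\xi+u(x)$ with
$u\in x^2E^1[[x]]$, and $d_v$-cocycles $\alpha_a$ with $\alpha_a(0)=a$ for
all $a\in E^1$.}

Assume that for some $j\geq2$ we have a series $v$ of this form, and
cochains $\alpha_a$ depending linearly on $a$, such that
$$\alpha_a(0)=a\>,\qquad d_v\alpha_a=x^jo_a\>.$$
For $j=2$ this can be arranged with $v=x\xi$, by \eqref{first}, because
$\xi a=0$ in cohomology. Since $d_vo_a=0$, the class of $o_a(0)$ is
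annihilated by $\xi$. By (a) we can write
$$[o_a(0)]=\varphi(a)+\xi c_a\>,\qquad\varphi(a)\in E^2,\quad c_a\in U_0\>,$$
with both terms linear in $a$.

We claim that if $e$ is a 2-cochain over $F[[x]]$ with $d_ve=x^io$ and
$0\leq i<j$, then $[o(0)]\in\xi H^2$. For $i=0$ the class is zero, and for
$i=1$ it is $\xi[e(0)]$ by \eqref{first}. For $i\geq2$, \eqref{first} gives
$\xi[e(0)]=0$. By (a),
$$e(0)=\sum_la_l\cup b_l+\xi\cup c+dg$$
with $a_l,b_l\in E^1$, $c\in U_0$ and $g$ an $F$-valued 1-cochain. Regard
the $b_l$ as untwisted cocycles, and put
$$e'=\sum_l\alpha_{a_l}\cup b_l+x^{-1}d_vc+d_vg\>.$$
Then $e'(0)=e(0)$, and $d_ve'$ is divisible by $x^j$. So $(e-e')/x$
satisfies the hypothesis of the claim with $i-1$ in place of $i$ and with
the same $o(0)$. The claim follows by induction on $i$.

For $a,b\in E^1$, apply the claim to
$e=x^{-1}(\alpha_a\cup b-a\cup\alpha_b)$. The Leibniz rule gives
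$$d_ve=x^{j-1}(o_a\cup b+a\cup o_b)\>.$$
Hence $\varphi(a)b+a\varphi(b)$ lies in $\xi H^2\cap E^3=0$. By Lemma~2
there is $u_j\in E^1$ with $\varphi(a)=u_ja$ for all $a$. Choose
1-cochains $g_a$, linear in $a$, with
$o_a(0)=u_j\cup a+\xi\cup c_a+dg_a$, and make the replacements
$$v\longmapsto v-x^ju_j\>,\qquad
\alpha_a\longmapsto\alpha_a-x^{j-1}c_a-x^jg_a\>.$$
Modulo $x^{j+1}$ these change $d_v\alpha_a$ by
$-x^j(u_j\cup a+\xi\cup c_a+dg_a)$. So our assumption now holds with $j+1$
in place of $j$. The corrections converge $x$-adically, and this completes
Step~1.

\vskip1ex\noindent\emph{Step 2. The series $u$ is zero.}

For $a,b\in E^1$ put $z_{ab}=\alpha_a(x)\cup\alpha_b(-x)$. This is a
cocycle for the twisting
$$v(x)+v(-x)=u(x)+u(-x)\>,$$
and $z_{ab}(0)=a\cup b$. If the series $u(x)+u(-x)$ were non-zero, then by
\eqref{first} its lowest coefficient would annihilate every product $ab$,
contrary to (b). Thus $v(-x)=-v(x)$, and $z_{ab}$ is an ordinary cocycle.
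Its class lies in $H^2\otimes_FF[[x]]$ and has constant term $ab$.

Now use \eqref{der} with $\chi=e^v$ and $\delta=d/dx$. It gives
$$\Big(\xi+\frac{du}{dx}\Big)[z_{ab}]=0\qquad\hbox{in }H^3\otimes_FF((x))\>.$$
The component of this equation in $E^3$ is $\frac{du}{dx}[z_{ab}]=0$. If
$u\neq0$, the lowest coefficient of $du/dx$ annihilates every $ab$, again
contrary to (b).

\vskip1ex\noindent\emph{Step 3.} We now know that every class in $E^1$
extends along $\xi$. Choose an automorphism $\tau$ of $F$ which moves
$U_0$. Then $[\tau\circ\xi]$ is a non-zero element of $E^1$. By
Theorem~\ref{rel} it annihilates $ab$ for all $a,b\in E^1$, and this
contradicts (b).
\end{proof}

\begin{rem}
For $k=\Q(\sqrt2)$ and $n=3$ the DGLA in question is easily written down.
The model of $T^3$ has generators $e_1,e_2,e_3$ in degree 0,
$y_1,y_2,y_3$ in degree 1 and $z$ in degree 2, with
$$\partial y_i=[e_{i+1},e_{i+2}]\>,\qquad\partial z=\sum_i[e_i,y_i]\>,$$
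the indices being taken modulo 3. Form the completed free product of two
copies over $k$. Let the Galois involution act on the scalars and exchange
the copies. The fixed part is $L(A_3(k))$, and it is not the model of any
complex.
\end{rem}

\begin{rem}
Theorem~\ref{rel} also shows that the geometric realization of
$L=L(A_n(k))$ \emph{loses} cohomology. Its fundamental group is
$G=\exp H_0(L)$. Over $F$, the Lie algebra $H_0(L)$ is the completed free
product of the abelian Lie algebras $U_i^*$. Given $\xi\in U_0$ and
$a\in E^1$, send a generator $e$ in any $U_i^*$ to the matrix
$$\begin{pmatrix}x\,\xi(e)&a(e)\\0&0\end{pmatrix}.$$
This exponentiates to a representation of $G$ over $F[[x]]$, whose upper
right entry extends $a$ along $\xi$. By Theorem~\ref{rel}, and the symmetry
among the $U_i$, all triple products of the degree one classes of $A_n(k)$
vanish in the cohomology of the discrete group $G$.
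\end{rem}

\section{Twisted connected sums}

To pass from a wedge to a connected sum one identifies the top classes.
Recall that an algebra $A$ satisfies \emph{Poincar\'e duality in dimension
$n$} if $A^n\cong\Q$ and all the pairings $A^p\times A^{n-p}\to A^n$ are
perfect.

\begin{thm}\label{pd}
For $n\leq3$, every Poincar\'e duality algebra of dimension $n$ is the
rational cohomology ring of a closed oriented $n$-manifold. For each
$n\geq4$ there is a Poincar\'e duality algebra $P$ of dimension $n$ which
is not the rational cohomology ring of any space, although
$P\otimes\R\cong H^*(T^n\#T^n;\R)$.
\end{thm}

\begin{proof}
For $n\leq2$ the algebras are those of the point, the circle and the
oriented surfaces. For $n=3$ the algebra is determined by an alternating
3-form on $A^1$, which can be made integral by rescaling a basis. Sullivan
\cite{S1} proved that every integral alternating 3-form is the cup product
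form of a closed oriented 3-manifold.

For $n\geq4$ take $k=\Q(\sqrt2)$. The top degree of $A_n(k)$ is a copy of
$k$. Let $P$ be the quotient of $A_n(k)$ by the kernel of the trace
$k\to\Q$ in that degree. Since $k\otimes\R=\R\times\R$, with the trace
becoming the sum, $P\otimes\R$ is the ring of $T^n\#T^n$. In particular
$P$ satisfies Poincar\'e duality. It agrees with $A_n(k)$ in degrees at
most three, so Theorem~\ref{wedge} applies.
\end{proof}

\begin{rem}
When $n$ is divisible by four, the intersection form of $P$ is hyperbolic,
since the multiples of one exterior generator form a Lagrangian subspace.
So $P$, with zero Pontryagin classes, meets every condition of the theorem
of Sullivan and Barge other than $P^1=0$.
\end{rem}

\section{A single circle}

The examples so far are arithmetic, and they become cohomology rings over
a larger field. The next one does not, and it has only one class of degree
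one. Let $B$ be the graded commutative $\Q$-algebra with generators $\xi$,
$b$, $\eta$, $a$ in degrees 1, 2, 3, 4 respectively, and relations
$$\xi a=\eta b\>,\qquad\xi b=0\>,\qquad b^2=0\>,\qquad a^3b=0\>,\qquad a^4=0\>.$$
It has dimension 16. As a module over the exterior algebra on $\eta$, it
is free on the elements
\begin{equation}\label{basis}
1,\quad\xi,\quad b,\quad a,\quad ab,\quad a^2,\quad a^2b,\quad a^3\>,
\end{equation}
of degrees $0,1,2,4,6,8,10,12$.

\begin{thm}\label{circle}
Let $F$ be any field of characteristic zero. There is no space $X$ with
$H^*(X;F)\cong B\otimes F$. In particular the DGLA $L(B)$, which has
exactly one generator of degree zero, is not the model of any complex.
\end{thm}

For the proof we need a commutative version of twisted cochains, in which
$\eta$ has been made exact. Suppose that $X$ exists. Represent $\xi$ by an
$F$-valued 1-cocycle.

\head{Twisted forms.} Let $R$ be a commutative $F$-algebra and $\chi$ a
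holonomy with values in $R$. An element of $\cA(R,\chi)$ assigns to each
singular simplex $s$ a polynomial differential form $\omega_s$ on the
standard simplex, with coefficients in $R$. It is required that
$f^*\omega_s=\chi(s_{0\,f(0)})\,\omega_{s\circ f}$ for every simplicial
operator $f$. The wedge product maps $\cA(R,\chi)\otimes\cA(R,\chi')$ to
$\cA(R,\chi\chi')$ and is graded commutative. We use the polynomial de~Rham
theorem with local coefficients \cite{S2,H}: integration over simplices
induces a natural isomorphism $H(\cA(R,\chi))\cong H^*(X;R_\chi)$, which
is multiplicative when $\chi=1$.

Represent $\eta$ by a closed form in $\cA(F,1)$. Adjoin a polynomial
variable $w$ of degree 2 with $dw=\eta$, and put
$$\cH^*(R,\chi)=H^*\big(\cA(R,\chi)[w]\big)\>.$$
These groups again have graded commutative products, under which
holonomies multiply. The operator $D=\partial/\partial w$ commutes with
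$d$. It acts on the groups $\cH^*$ as an $R$-linear derivation of degree
$-2$. On forms it is surjective with kernel $\cA(R,\chi)$, so there is an
exact sequence
\begin{equation}\label{wang}
H^j(X;R_\chi)\longrightarrow\cH^j(R,\chi)
\stackrel{D}{\longrightarrow}\cH^{j-2}(R,\chi)\>.
\end{equation}
When $R=F[[x_1,\ldots,x_r]]$ and $\ell$ is a linear form in the $x_i$, we
write $\cH^j(\ell)$ for $\cH^j(R,e^{\ell\xi})$. Lemma~3 shows that for
$j=2,4,\ldots,12$ this $R$-module is cyclic, and that it is free for
$j\geq4$. Its generators are the elements whose value at the origin is a
non-zero multiple of the monomial of degree $j$ in \eqref{basis}.

\begin{proof}[Proof of Theorem~\ref{circle}]
Over $F[[x]]$ choose generators
$$\beta\in\cH^2(x)\>,\qquad\alpha\in\cH^4(x)\>,\qquad\gamma\in\cH^8(x)\>,$$
with values $b$, $a$, $a^2$ at the origin. Write $D\alpha=f(x)\beta$. Then
$f(0)=0$, because $D$ vanishes on $\cH^*(F,1)$ by Lemma~3. On the other
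hand $f\neq0$. Otherwise \eqref{wang} would show that some class
$a+c\,\xi\eta$, with $c\in F$, extends along $\xi$. By \eqref{first} this
would give $\xi a=0$, whereas $\xi a=\eta b\neq0$.

We write $\alpha_i$, $\beta_i$ for the images of $\alpha$, $\beta$ under
the substitution $x\mapsto x_i$. All the classes below have even degree,
so they commute.

\vskip1ex\noindent\emph{Step 1. After multiplying $\beta$ by a unit,
$\beta_1\alpha_2=\alpha_1\beta_2$.}

Both products generate $\cH^6(x_1+x_2)$. So
$\beta_1\alpha_2=\rho(x_1,x_2)\,\alpha_1\beta_2$ for a unit $\rho$ of
$F[[x_1,x_2]]$. The module $\cH^{10}(x_1+x_2+x_3)$ is free on
$\alpha_1\alpha_2\beta_3$. Expressing $\beta_1\alpha_2\alpha_3$ in terms of
this generator in two ways gives
$$\rho(x_1,x_2)\,\rho(x_2,x_3)=\rho(x_1,x_3)\>.$$
Hence $\rho(x_1,x_2)=\rho(x_1,0)/\rho(x_2,0)$. Replace $\beta$ by
$\beta/\rho(x,0)$, and $f$ by $f\rho(x,0)$.

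\vskip1ex\noindent\emph{Step 2. After multiplying $\beta$ by a constant,
$D\alpha=x\beta$.}

Over $F[[y,x_3]]$, the element $\gamma(y)\beta_3$ generates
$\cH^{10}(y+x_3)$. So there is a series $h$ with
$$D\gamma(y)\cdot\alpha_3=h(y,x_3)\,\gamma(y)\beta_3\>.$$
Substitute $y=x_1+x_2$. The elements $\gamma(x_1+x_2)$ and
$\alpha_1\alpha_2$ both generate $\cH^8(x_1+x_2)$, so they differ by a
unit. Therefore
$$D(\alpha_1\alpha_2)\cdot\alpha_3=h(x_1+x_2,x_3)\,\alpha_1\alpha_2\beta_3\>.$$
By the Leibniz rule and Step~1, the left-hand side is
$(f(x_1)+f(x_2))\,\alpha_1\alpha_2\beta_3$. Thus
$f(x_1)+f(x_2)=h(x_1+x_2,x_3)$. Differentiating, $f'(x_1)=f'(x_2)$. So $f$
is a non-zero constant multiple of $x$, as required.

\vskip1ex\noindent\emph{Step 3.} Put $x_3=-x_1-x_2$, and extend the
coefficients to the fraction field $\Omega$ of $F[[x_1,x_2]]$. We have
classes $\alpha_i,\beta_i\in\cH^*(\Omega,e^{x_i\xi})$ for $i=1,2,3$, with
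\begin{equation}\label{rules}
D\alpha_i=x_i\beta_i\>,\qquad\beta_i\alpha_j=\alpha_i\beta_j\>.
\end{equation}
A product of three classes, one for each index, has trivial holonomy. By
Lemma~3 it lies in $(B/\eta B)\otimes\Omega$, where $D$ acts as zero. The
product $\kappa=\beta_1\alpha_2\alpha_3$ is non-zero, since it is a power
series whose value at the origin is a non-zero multiple of $a^2b$.

By Lemma~1 there is a derivation $\delta$ of $\Omega$ over $F$ with
$$\delta x_1=1\>,\qquad\delta x_2=0\>,\qquad
\delta e^{\lambda_1x_1+\lambda_2x_2}=0\quad(\lambda_1,\lambda_2\in F)\>.$$
It annihilates all our holonomies and the form $\eta$. So it acts on the
twisted forms through their coefficients, and hence on the groups $\cH^*$.
This action commutes with $D$ and is a derivation of the products. For
$\{i,j,l\}=\{1,2,3\}$ put
$$p_i=(\delta\alpha_i)\,\alpha_j\beta_l\>,\qquad
q_i=(\delta\beta_i)\,\alpha_j\alpha_l\>.$$
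By \eqref{rules}, $p_i$ does not depend on the order of $j$ and $l$. Apply
$\delta$ to the identity $\beta_1\alpha_2=\alpha_1\beta_2$ and multiply by
$\alpha_3$. This gives $q_1+p_2=p_1+q_2$, that is,
$$q_1-p_1=q_2-p_2\>.$$
Next, since $x_j+x_l=-x_i$,
\begin{align*}
0=D\big((\delta\alpha_i)\,\alpha_j\alpha_l\big)
 &=\delta(x_i\beta_i)\,\alpha_j\alpha_l+(x_j+x_l)\,p_i\\
 &=(\delta x_i)\,\kappa+x_i(q_i-p_i)\>.
\end{align*}
For $i=2$ this says that $q_2-p_2=0$. For $i=1$ it then says that
$\kappa=0$, a contradiction.
\end{proof}

\begin{rem}
One may compare this with the interval of \cite{LS}. On the cellular
cochains of a circle with holonomy $t=e^x$, the differential is
multiplication by $t-1$, and the cup product is not commutative. Steps~1
and~2 show that a commutative and associative product forces $\log t$ in
its place. The ratio of the two is the Bernoulli series $x/(e^x-1)$ of the
Lawrence--Sullivan formula. The relations of $B$ make the ratio $x_1/x_2$
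of two such logarithms an invariant of twisted cohomology, and Step~3
shows that no space can have this invariant.
\end{rem}

\section{Attaching 2-cells}

We finish by showing that nothing goes wrong before the 3-cells, provided
that infinite complexes are allowed. The device of solving an infinite
system of commutator equations is borrowed from the theory of homology
localization of groups \cite{Bo,FOS}.

\begin{thm}\label{two}
Let $L$ be a completed free DGLA with generators $e_1,\ldots,e_m$ in degree
$0$ and $y_1,\ldots,y_s$ in degree $1$, where the $r_j=\partial y_j$ are
arbitrary Lie series in the $e_i$. Then $L$ is a model of a countable
2-complex.
\end{thm}

\begin{proof}
Let $G$ be the group of exponentials of Lie series in the $e_i$. Let $G_n$
be the subgroup of those whose logarithm has no terms of length less than
$n$, and put $t_i=\exp e_i$. Every $g\in G$ satisfies an equation
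\begin{equation}\label{eqn}
g^N=t_1^{M_1}\cdots t_m^{M_m}\,(t_1,g_1)\cdots(t_m,g_m)\>,
\end{equation}
where $N\geq1$ and the $M_i$ are integers, $g_i\in G$, and $(\ ,\ )$ is the
group commutator. To see this, choose $N$ and the $M_i$ so that the
equation holds modulo $G_2$. Every Lie polynomial of length $n\geq2$ has
the form $\sum[e_i,l_i]$. So an error in $G_n/G_{n+1}$ can be removed by
multiplying the $g_i$ by elements of $G_{n-1}$, and these corrections
converge.

Fix one such equation for each $g$. Let $S\subset G$ be a countable set
which contains the elements $\exp r_j$ and is closed under
$g\mapsto g_i$. Let $X$ be the 2-complex with one vertex, one loop for each
$t_i$, and one further loop for each $g\in S$. Attach a 2-cell along
\eqref{eqn} for each $g\in S$, and a 2-cell along the loop of $\exp r_j$
for each $j$.

The based model of such a complex has a generator of degree 0 for each loop
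and one of degree 1 for each 2-cell. The differential of a 2-cell is the
Baker--Campbell--Hausdorff product along its attaching word \cite{BFMT}.
Send the loop of $t_i$ to $e_i$ and the loop of $g$ to $\log g$. Send the
2-cells of the first kind to zero, and those of the second kind to the
$y_j$. By \eqref{eqn} this defines a morphism of DGLAs to $L$.

Consider the induced map on generators, with the linear parts of the
differentials. It is surjective. Its kernel has a basis consisting of the
2-cells of the first kind and their boundaries $N[g]-\sum M_i[t_i]$, and so
is acyclic. Filtering by bracket length, we conclude that the morphism is
a quasi-isomorphism.
\end{proof}

\begin{rem}
Take $L=L(A_2(k))$ with $k=\Q(\sqrt2)$. The second resonance variety of its
ring is the union of the two irrational planes $U_0$ and $U_1$. By
\cite{DPS}, $L$ is not the model of a finite complex. By
Theorem~\ref{two} it is the model of an infinite one. So irrational
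resonance alone does not prevent a DGLA from being a model. The triple
products in Theorem~\ref{rel} are needed.
\end{rem}

\section{Appendix: Three lemmas}

This section contains the algebraic facts quoted above.

\head{Lemma 1.}\quad\emph{Let $F$ be a field of characteristic zero, and
let $\Omega$ be the fraction field of $F[[x_1,\ldots,x_r]]$. Given
$c_1,\ldots,c_r\in F$ and a $\Q$-linear map $\tau\colon F^r\to F$, there is
a derivation $\delta$ of $\Omega$ over $F$ such that}
$$\delta x_i=c_i\>,\qquad
\delta e^{\lambda\cdot x}=\tau(\lambda)\,e^{\lambda\cdot x}\quad(\lambda\in F^r)\>.$$

\begin{proof}
A polynomial multiple of $e^{\lambda\cdot x}$ is a generalized eigenvector
of the operators $\partial/\partial x_i$, with eigenvalues $\lambda_i$. So
the series $e^{\lambda\cdot x}$, for $\lambda\in F^r$, are linearly
independent over $F[x_1,\ldots,x_r]$. Let $\lambda$ run through a
$\Q$-basis of $F^r$. It follows that these $e^{\lambda\cdot x}$, together
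with the $x_i$, are algebraically independent over $F$. We may therefore
prescribe $\delta$ on them, and in characteristic zero a derivation extends
to any larger field. The formula then holds for all $\lambda$, because
$\lambda\mapsto\delta e^{\lambda\cdot x}/e^{\lambda\cdot x}$ is additive,
hence $\Q$-linear.
\end{proof}

\head{Lemma 2.}\quad\emph{Let $U_1,\ldots,U_m$ be finite dimensional vector
spaces over $F$ of dimension at least three. Put
$E^p=\bigoplus_i\Lambda^pU_i$, with zero products between different
summands. If a linear map $\varphi\colon E^1\to E^2$ satisfies
$\varphi(a)b+a\varphi(b)=0$ for all $a$ and $b$, then there is $u\in E^1$
with $\varphi(a)=ua$ for all $a$.}

\begin{proof}
For $a\in U_i$ and $b\in U_j$ with $i\neq j$, the two terms lie in
different summands, so both vanish. Thus the component of $\varphi(a)$ in
$\Lambda^2U_j$ is annihilated by $U_j$. It is zero, since $\dim U_j\geq3$.
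So we may suppose that there is a single summand, with basis
$e_1,\ldots,e_n$.

Taking $a=b=e_i$ gives $e_i\varphi(e_i)=0$. Hence $\varphi(e_i)=u_ie_i$
with $u_i=\sum_{l\neq i}u_{il}e_l$. Taking $a=e_i$ and $b=e_j$ gives
$(u_i-u_j)e_ie_j=0$. Thus $u_{il}=u_{jl}$ whenever $l\neq i,j$. Let $u$ have
this common value as its $l$th coordinate.
\end{proof}

\head{Lemma 3.}\quad\emph{Suppose that $H^*(X;F)\cong B\otimes F$, and use
the notation of \S5.}
\begin{itemize}
\item[(i)] \emph{For every commutative $F$-algebra $R$ we have
$\cH^*(R,1)=(B/\eta B)\otimes R$ as rings, and $D$ acts on this as zero.}
\item[(ii)] \emph{Let $R=F[[x_1,\ldots,x_r]]$ and $j\in\{2,4,\ldots,12\}$.
Evaluation at the origin identifies
$\cH^j(\ell)/(x_1,\ldots,x_r)\cH^j(\ell)$ with the line $\cH^j(F,1)$. The
module $\cH^j(\ell)$ is cyclic, and it is free if $j\geq4$.}
\end{itemize}

\begin{proof}
(i) Filter $\cA(R,1)[w]$ by the degree in $w$. This filtration is finite in
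each degree. The first page of its spectral sequence is $(B\otimes R)[w]$,
with differential $\eta\,\partial/\partial w$. Since $B$ is free over the
exterior algebra on $\eta$, the second page is $(B/\eta B)\otimes R$, placed
at $w^0$. So the ring map $H^*(X;R)\to\cH^*(R,1)$ is surjective, and its
kernel is generated by $\eta$. Then $D=0$ by \eqref{wang}.

(ii) The $R$-valued cochains are the power series in $F$-valued cochains.
On them $d_{\ell\xi}-d$ is $R$-linear and raises the order in the $x_i$.
Choose a contraction of $C^*(X;F)$ onto its cohomology. The homological
perturbation lemma then shows that $H^*(X;R_{e^{\ell\xi}})$ is the
cohomology of an $R$-linear differential on $B\otimes R$. So it is finitely
generated. By \eqref{wang} and induction on the degree, every $\cH^j(\ell)$
is finitely generated.

We now use induction on $r$, proving at the same time that $\cH^j(\ell)=0$
for odd $j\geq3$. The case $r=0$ follows from (i) and \eqref{basis}. Write
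$\overline\cH{}^j$ for the groups over $R/(x_r)$. Polynomial forms extend
from the boundary of a simplex to its interior, so reduction modulo $x_r$ is
surjective on twisted forms. We obtain a long exact sequence
$$\overline\cH{}^{j-1}\longrightarrow\cH^j(\ell)
\stackrel{x_r}{\longrightarrow}\cH^j(\ell)\longrightarrow
\overline\cH{}^j\longrightarrow\cH^{j+1}(\ell)\>.$$
For odd $j\geq3$ it shows that $x_r$ is surjective on $\cH^j(\ell)$, which
therefore vanishes by Nakayama's lemma. For even $j\geq2$ it follows that
$\cH^j(\ell)/x_r\cH^j(\ell)=\overline\cH{}^j$. This gives the assertion about
evaluation, and $\cH^j(\ell)\cong R/I$ for some ideal $I$.

If $j\geq4$, then $\overline\cH{}^j$ is free of rank one, so $I\subset(x_r)$.
Also $\overline\cH{}^{j-1}=0$, so $x_r$ is injective on $R/I$. Hence
$I=x_rI$, and $I=0$.
\end{proof}

\end{document}
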